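\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,tabularx}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ve}[1]{\mathbf{#1}}

\begin{document}
\title{Exponential Migration Is Necessary\\ for Online Makespan Minimization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In online scheduling with migration factor $\beta$, the arrival of a job of size $p$ allows us to reassign earlier jobs of total size $\beta p$.
Sanders, Sivadasan, and Skutella [ICALP 2004] showed that on identical machines the makespan can be kept within a factor $1+\eps$ of the optimum with $\beta = 2^{\Oh((1/\eps)\log^2(1/\eps))}$.
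For bin packing, a similar exponential factor was later reduced to a polynomial one.
Whether this is possible for the makespan has remained open.

We show that it is not: every $(1+\eps)$-competitive algorithm has migration factor $2^{\Omega(1/\eps)}$, whatever its running time.
We nearly match this with an algorithm of migration factor $2^{\Oh((1/\eps)(\log\log(1/\eps))^2)}$.
It rests on a proximity theorem for a block-structured configuration program, proved by the method that Knop, Kouteck\'y, Levin, Mnich, and Onn developed for huge $N$-fold integer programs.

We also determine when amortization helps.
If jobs may depart, the exponential lower bound persists.
If jobs only arrive, an amortized migration factor polynomial in $1/\eps$ suffices.
\end{abstract}

\section{Introduction}
In this paper we study how much of a schedule must be rearranged to keep it nearly optimal while new jobs arrive.

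Consider \emph{makespan minimization on identical machines}.
Jobs with positive sizes are assigned to $m$ machines, the \emph{load} of a machine is the total size of its jobs, and the \emph{makespan} is the largest load.
We write $\OPT$ for the least possible makespan of the jobs present.
If jobs arrive one by one and every assignment is final, then no algorithm can stay arbitrarily close to $\OPT$.
Sanders, Sivadasan, and Skutella~\cite{SSS} therefore let each new job pay for a limited amount of repair.

\begin{center}
\begin{tabularx}{\textwidth}{lX}
\multicolumn{2}{l}{\textsc{Online Makespan Minimization with Migration}}\\
\textbf{Input:} & A number $m$ of machines and a sequence of jobs, revealed one at a time.\\
\textbf{Maintain:} & A schedule of makespan at most $(1+\eps)\OPT$. When a job of size $p$ arrives, the earlier jobs that change their machine may have total size at most $\beta p$.
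\end{tabularx}
\end{center}

Such an algorithm is \emph{$(1+\eps)$-competitive} with \emph{migration factor} $\beta$.
It has \emph{amortized} migration factor $\beta$ if, at every time, the total size of all reassignments so far is at most $\beta$ times the total size of all arrivals so far.
In the variant where jobs may also depart, departures are counted along with arrivals.

The main result of~\cite{SSS} is that $\beta = 2^{\Oh((1/\eps)\log^2(1/\eps))}$ suffices for all $m$.
After rounding, the large jobs have few types, and a schedule is a decomposition of the vector of their multiplicities into $m$ \emph{configurations}, one per machine.
An arrival changes one entry of this vector, and the sensitivity theorem of Cook et al.~\cite{CGST} bounds the number of configurations that have to change.

Epstein and Levin~\cite{EL} transferred this approach to bin packing, again with exponential migration, and Jansen and Klein~\cite{JK} then achieved polynomial migration for that problem.
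Their algorithm may open a few extra bins, whereas a scheduler has no extra machines.
This leaves the following question; see also the discussion in~\cite{GSV}.
\begin{quote}
\emph{Can the makespan be kept within a factor $1+\eps$ of the optimum with a migration factor polynomial in $1/\eps$?}
\end{quote}

\subsection{Our contributions}
We answer the question in the negative and locate the best migration factor almost exactly.
We also show that the answer changes under amortization.

\begin{theorem}\label{thm:main}
Let $0<\eps\le 1/2000$.
\begin{enumerate}
\item\label{p:lower} If $m\ge 7\cdot 2^{1/(540\eps)}$, then every $(1+\eps)$-competitive algorithm has migration factor at least $2^{1/(540\eps)-2}$.
If jobs may also depart, the same bound holds for the amortized migration factor.
\item\label{p:upper} There is a $(1+\eps)$-competitive algorithm with migration factor $2^{\Oh((1/\eps)(\log\log(1/\eps))^2)}$.
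\item\label{p:amort} There is a $(1+\eps)$-competitive algorithm with amortized migration factor $\Oh(\eps^{-4}\log^5(1/\eps))$.
\end{enumerate}
The algorithms of parts~\ref{p:upper} and~\ref{p:amort} are for arrivals only.
They are deterministic, their bounds do not depend on $m$, and for fixed $\eps$ they run in polynomial time.
\end{theorem}

To the best of our knowledge, no superpolynomial lower bound was known, and the bound of~\cite{SSS} was the best upper bound, with or without amortization.
Parts~\ref{p:lower} and~\ref{p:upper} leave a gap of $(\log\log(1/\eps))^2$ in the exponent, which we do not close.

Our proximity arguments come from the proximity theorem of Knop et al.~\cite[Section~3]{KKLMO} for huge $N$-fold integer programs.
There, the difference of two solutions is first decomposed inside each block, and the Steinitz Lemma is then applied only to the rows that link the blocks.
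The resulting bound is exponential in the number of linking rows, but not in the number of blocks.

\paragraph{Upper bounds.}
The usual configuration program has $\Theta((1/\eps)\log(1/\eps))$ rows, and all of them are linking.
For part~\ref{p:upper} we group equal jobs into \emph{bundles} and make each job type a block of its own.
Machines then see only a coarse class of each bundle, and only $\Oh((1/\eps)\log\log(1/\eps))$ linking rows remain.
For part~\ref{p:amort} we reserve room for future jobs by a rule under which every wrong guess eliminates many possible futures.
A proximity bound lets us guess on a coarse scale, which makes the number of wrong guesses independent of $m$.

\paragraph{Lower bound.}
In~\cite{KKLMO}, a separable convex cost draws the configurations of an optimal decomposition close together.
A similar effect appears in our hard instances.
The total convex cost of the jobs is the same in every schedule, and we choose it so small that each machine has only two possible contents.
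These binary choices are wired into a chain that doubles at every level.
Convexity keeps distant levels from interacting, so $\ell$ levels need only integer sizes of order $\ell$.

\subsection{Related Work}
\paragraph{Scheduling and packing with migration.}
Skutella and Verschae~\cite{SV} gave $(1+\eps)$-competitive algorithms for arrivals and departures, both for the makespan and for maximizing the minimum load.
Their amortized migration factor is $2^{\Oh((1/\eps)\log^2(1/\eps))}$.
Our lower bound applies to both objectives, so this exponent is optimal up to the logarithmic factors.
G\'alvez, Soto, and Verschae~\cite{GSV} obtained polynomial migration at the ratio $4/3+\eps$ by maintaining a variant of the longest-processing-time schedule.
Polynomial migration is also known for bin packing with departures~\cite{BJK}.

\paragraph{Sensitivity of configuration programs.}
The closest earlier lower bound is by Berndt, Jansen, and Lassota~\cite{BJL}.
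They showed that sensitivity is exponential in the number of rows for programs formed by a subset of the columns of a configuration program.
This does not bind a scheduler, which may use every configuration and may exceed the optimum by a factor $1+\eps$.
For recent work on proximity for general programs with few rows see~\cite{KX}.
Offline high-multiplicity bin packing was recently shown to be fixed-parameter tractable~\cite{KK}.

\paragraph{Tools.}
The pigeonhole argument on Steinitz prefix sums is due to Eisenbrand and Weismantel~\cite{EW}.
The exchange in Lemma~\ref{lem:tidy} is that of Jansen, Klein, and Verschae~\cite{JKV}, which follows Eisenbrand and Shmonin~\cite{ES}.
Gluing items together was used by Rothvo{\ss}~\cite{Rot} and, for the makespan, by Berndt et al.~\cite{BDJR}.
The guessing rule of Section~\ref{sec:amort} is a centerpoint argument in the spirit of nested convex body chasing~\cite{ABCGL}, although our sets are not convex.

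\paragraph{Paper Organization.}
Section~\ref{sec:prelim} sets up the rounding and the Steinitz argument shared by both algorithms.
Sections~\ref{sec:lower}, \ref{sec:upper}, and~\ref{sec:amort} prove the three parts of Theorem~\ref{thm:main}; Section~\ref{sec:lower} can be read on its own.
Section~\ref{sec:directions} lists open questions.

\section{Preliminaries}\label{sec:prelim}
We let $\N=\{0,1,\dots\}$, and $\log$ is the binary logarithm.
Vectors are in boldface, $\ve 1$ is the all-ones vector, and $\ve e_j$ is a unit vector.
Inequalities, maxima, and floors of vectors are taken coordinatewise, and $\ve x^+=\max\{\ve x,\ve 0\}$.

\subsection{Rounding and Configurations}
For the algorithms we assume $\eps=2^{-k}$ with an integer $k\ge2$ and put $E=1/\eps$.
We prove the ratio $1+6\eps$; rescaling $\eps$ then gives Theorem~\ref{thm:main}.

A \emph{grid number} is a number $\mu2^e$ with $\mu\in\{E,\dots,2E-1\}$ and $e\in\Z$.
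Grid numbers are closed under doubling, each interval $[x,2x)$ with $x>0$ contains $E$ of them, and consecutive ones differ by a factor of at most $1+\eps$.
The \emph{rounded size} of a job is the largest grid number not exceeding its size.
The \emph{rounded load} of a machine is the total rounded size of its large jobs, which we define next.

Given a grid number $T$, let $\Lambda$ be the power of two with $T\le\Lambda<2T$.
A job is \emph{large} if its rounded size is at least $\eps\Lambda$.
Otherwise it is \emph{small}, and then its size is less than $\eps\Lambda$.
The \emph{threshold} of the current jobs is the least grid number $T$ such that
\begin{enumerate}
\item[(i)] every job has size at most $T$, and the total size is at most $mT$; and
\item[(ii)] the jobs that are large for $T$ have a schedule with all rounded loads at most $T$.
\end{enumerate}
Every grid number $T\ge\OPT$ satisfies both conditions, so the threshold is at most $(1+\eps)\OPT$.
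For a fixed $T$ an arrival can only make the conditions harder, so the threshold never decreases.
From now on $T$ is the current threshold, computed with the newest job included.

The \emph{types} are the $d=kE+1$ grid numbers $p_1,\dots,p_d$ in $[\eps\Lambda,\Lambda]$.
Each is a multiple of $\eps^2\Lambda$.
A \emph{configuration} is a vector $\ve c\in\N^d$ with $\sum_jp_jc_j\le T$; it satisfies $\|\ve c\|_1\le E$.
A \emph{packing} of $\ve u\in\N^d$ is a list of $m$ configurations with sum $\ve u$.
Let $\FF$ be the set of vectors that have a packing.
It is \emph{down-closed} in $\N^d$, and by~(ii) it contains the multiplicity vector of the large jobs.

The next lemma is the standard way of disposing of small jobs, cf.~\cite{SSS}.

\begin{lemma}\label{lem:small}
Suppose a rule maintains a schedule of the large jobs with rounded loads at most $T+\eps\Lambda$.
Then it extends to a $(1+6\eps)$-competitive algorithm whose migration in each step is at most $3Z$, where $Z$ is the total size of the large jobs that the rule places or moves in that step.
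\end{lemma}
\begin{proof}
We keep all loads at most $(1+4\eps)T\le(1+6\eps)\OPT$.
Jobs that cease to be large stay where they are.
The large jobs on a machine have total size at most $(1+\eps)(1+2\eps)T\le(1+4\eps)T$.
After the rule has acted, take small jobs off each overloaded machine until it obeys the bound.
Such a machine has just received large jobs of some total size $z\ge\eps\Lambda$, so it loses small jobs of total size at most $z+\eps\Lambda\le2z$.
Put these jobs, and the new job if it is small, one by one on a least loaded machine.
By~(i) that machine has load at most $T$ before and at most $(1+2\eps)T$ after.
\end{proof}

For fixed $\eps$, dynamic programming over multiplicity vectors decides membership in $\FF$ and finds packings in time polynomial in $m$.
Hence $T$ is computable in polynomial time as well.

\subsection{Zero-Sum Groups and the Steinitz Lemma}
\begin{proposition}[Steinitz Lemma~\cite{GS}]\label{prop:steinitz}
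Fix any norm on $\R^r$.
A finite family of vectors of norm at most $1$ with sum $\ve0$ can be ordered so that every prefix sum has norm at most $r$.
\end{proposition}

\begin{lemma}\label{lem:groups}
Let $\omega_1,\dots,\omega_r\in(0,1]$ and $\|\ve x\|_\omega=\sum_a\omega_a|x_a|$.
Every finite family of vectors in $\Z^r$ with $\|\cdot\|_\omega\le2$ and sum $\ve0$ can be partitioned into \emph{groups} such that each group has sum $\ve0$ and at most $\prod_a(23/\omega_a)$ members.
\end{lemma}
\begin{proof}
The number of $\ve x\in\Z^r$ with $\|\ve x\|_\omega\le2r$ is at most
\[
e^{2r}\sum_{\ve x\in\Z^r}e^{-\|\ve x\|_\omega}\le e^{2r}\prod_a\Bigl(1+\frac2{\omega_a}\Bigr)\le\prod_a\frac{23}{\omega_a}\enspace.
\]
Suppose the family has more members than this, say $n$, and order it by Proposition~\ref{prop:steinitz}.
Two of the prefix sums of lengths $0,\dots,n-1$ coincide.
The vectors between them form a nonempty proper subfamily with sum $\ve0$.
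Apply induction to this subfamily and to its complement.
\end{proof}

When the bound on the group size is a constant, the groups can be found one at a time by exhaustive search in polynomial time.

\section{Exponential Migration: Part~\ref{p:lower} of Theorem~\ref{thm:main}}\label{sec:lower}
In this section we prove the following.

\begin{theorem}\label{thm:lower}
Let $\ell\ge3$ be an integer, $m\ge7(2^\ell-1)$, and $\eps<1/(540\ell+90)$.
Every $(1+\eps)$-competitive algorithm on $m$ machines has migration factor at least $2^\ell$.
If jobs may depart, its amortized migration factor is at least $2^\ell$.
\end{theorem}

Part~\ref{p:lower} of Theorem~\ref{thm:main} follows by taking the largest $\ell$ with $540\ell+90<1/\eps$.
Indeed, this $\ell$ is at least $3$ and lies between $1/(540\eps)-2$ and $1/(540\eps)$.

\subsection{Items and Switches}
Let $W=90\ell+15$ and $T=6W$, so $\eps T<1$.
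There are four \emph{colors} $1,2,3,4$ with offsets $(s_1,s_2,s_3,s_4)=(0,1,3,7)$.
The ten sums $s_\theta+s_{\theta'}$ with $\theta\le\theta'$ are distinct and lie in $[0,14]$.
A \emph{position} is an integer $x\in[0,3\ell]$ with $x\not\equiv2\pmod3$.
An \emph{item} of kind $(\theta,x)$ is a job of size
\[
W+15x+s_\theta\in[W,\,3W/2)\enspace.
\]
Thus the total size of two items determines their two colors and the sum of their positions.

A \emph{switch} $S$ consists of an arc $\theta\to\theta'$ between distinct colors and an interval $[x,x']$ between positions $x<x'$.
Its two \emph{fillings} are the pairs of item kinds
\[
S^+=\{(\theta,x),(\theta',x')\}\qquad\text{and}\qquad S^-=\{(\theta,x'),(\theta',x)\}\enspace.
\]
They are disjoint and have the same total size $h_S\in[2W,3W)$.
A \emph{host} of $S$ is a job of size $T-h_S>T/2$.

For each \emph{level} $t=0,\dots,\ell-1$ we use six switches, with the following multiplicities $z_S$.
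\begin{center}
\begin{tabular}{lll}
arc & interval & $z_S$\\\hline
$1\to2$ and $3\to4$ & $[3t,\,3t+3]$ & $2^t$ each\\
$2\to3$ & $[3t,\,3t+1]$ & $2^t$\\
$1\to3$ and $2\to4$ & $[3t+1,\,3t+3]$ & $2^t$ each\\
$4\to1$ & $[3t+1,\,\min\{3t+4,3\ell\}]$ & $2^{t+1}$
\end{tabular}
\end{center}
Let $\mathcal S$ be the set of these $6\ell$ switches.
Their multiplicities sum to $m_0=7(2^\ell-1)$.
One further switch $R\notin\mathcal S$, the \emph{trigger}, has the arc $4\to1$ and the interval $[0,1]$.

Regard fillings as vectors indexed by item kinds, and put
\[
\partial S=S^+-S^-=(\ve e_\theta-\ve e_{\theta'})\otimes(\ve e_x-\ve e_{x'})\enspace.
\]

\begin{lemma}\label{lem:chain}
The vectors $\partial S$ with $S\in\mathcal S$ are linearly independent, and $\partial R+\sum_{S\in\mathcal S}z_S\,\partial S=\ve0$.
\end{lemma}
\begin{proof}
Call the interval between two consecutive positions a \emph{segment}.
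The vectors $\ve e_y-\ve e_{y'}$ of the segments $[y,y']$ are linearly independent, and $\ve e_x-\ve e_{x'}$ is their sum over the segments in $[x,x']$.
Hence $\sum_S\lambda_S\,\partial S=\ve0$ holds if and only if, for every segment, the values $\lambda_S$ of the switches covering it form a circulation on the four colors.

The segment $[3t,3t+1]$ is covered by the arcs $1\to2$, $2\to3$, $3\to4$ of level $t$ and by the arc $4\to1$ of level $t-1$, for which we take the trigger when $t=0$.
These form one cycle, so a circulation gives them a common value $\lambda$.
The segment $[3t+1,3t+3]$ is covered by the arcs $1\to2$, $2\to4$, $1\to3$, $3\to4$, $4\to1$ of level $t$.
Here conservation says exactly that $2\to4$ and $1\to3$ also carry $\lambda$, and that $4\to1$ carries $2\lambda$.
By induction on $t$, the solutions on $\mathcal S\cup\{R\}$ are precisely those with $\lambda_S=z_S\lambda_R$ for all $S\in\mathcal S$.
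Taking $\lambda_R=0$ and $\lambda_R=1$ gives the two claims.
\end{proof}

\subsection{Two Rigid Instances}
The instance $I^+$ consists of $z_S$ hosts of $S$ and $z_S$ copies of the filling $S^+$ for each $S\in\mathcal S$, together with $m-m_0$ jobs of size $T$.
The instance $I^-$ is defined in the same way with $S^-$.
Both have total size $mT$ and optimum $T$.

By Lemma~\ref{lem:chain}, the multisets $I^+\cup R^+$ and $I^-\cup R^-$ are equal.
As $R^+$ and $R^-$ are disjoint, there is a multiset $J$ of jobs with
\begin{equation}\label{eq:common}
I^+=J\cup R^-\qquad\text{and}\qquad I^-=J\cup R^+\enspace.
\end{equation}
So the two instances differ in only two jobs each.

\begin{lemma}\label{lem:rigid}
In every schedule of $I^+$ with makespan less than $T+1$, each host of each switch $S$ shares its machine with exactly the filling $S^+$.
The same holds for $I^-$ and $S^-$.
\end{lemma}
\begin{proof}
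Sizes are integers, so every load equals $T$.
The jobs of size $T$ are alone on their machines, and each of the other $m_0$ machines has exactly one host.
A host of $S$ leaves room $h_S\in[2W,3W)$, which one item cannot fill and three items exceed.
So it is joined by two items.
If $S$ has the arc $\theta\to\theta'$ and the interval $[x,x']$, then these are of kinds $(\theta,y)$ and $(\theta',y')$ with $y+y'=x+x'$.

We claim that $|y-y'|\ge x'-x$.
The two sides have equal parity, so this is clear if $x'-x=1$.
The other intervals have the forms $[3t+1,3t+3]$, $[3t,3t+3]$, and $[3t+1,3t+4]$.
For each of them the only closer pair of integers with the same sum contains $3t+2$, which is not a position.
This proves the claim.
Consequently,
\begin{equation}\label{eq:convex}
y^2+(y')^2\ge x^2+(x')^2\enspace,
\end{equation}
with equality only if the two items form $S^+$ or $S^-$.

Sum~\eqref{eq:convex} over all hosts.
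The left side becomes the sum of the squared positions of all items.
By the definition of $I^+$, so does the right side.
Hence equality holds for every host.
Let $\lambda_S$ be the number of hosts of $S$ that are joined by $S^-$.
Counting items of each kind gives $\sum_{S\in\mathcal S}\lambda_S\,\partial S=\ve0$, so all $\lambda_S$ vanish by Lemma~\ref{lem:chain}.
The proof for $I^-$ is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $\sigma^+$ and $\sigma^-$ be $(1+\eps)$-approximate schedules of $I^+$ and $I^-$.
Lemma~\ref{lem:rigid} applies to both, since $\eps T<1$.
In $\sigma^+$, at least $m_0-1$ hosts share their machine with an item of $J$.
Choose one such item for each of these hosts.
The item belongs to $S^+$ and not to $S^-$, so in $\sigma^-$ it is separated from its host.
Thus the host or the item has different machines in $\sigma^+$ and $\sigma^-$.
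The chosen pairs are disjoint, so
\begin{equation}\label{eq:far}
\text{the jobs of $J$ on which $\sigma^+$ and $\sigma^-$ disagree have total size at least $(m_0-1)W$.}
\end{equation}

Present $J$ to the algorithm, and continue either with $R^-$ or with $R^+$.
By~\eqref{eq:common}, the two runs end in such schedules $\sigma^+$ and $\sigma^-$.
Every job counted in~\eqref{eq:far} moves during at least one of the two continuations.
Each continuation has total size less than $3W$.
Hence $6W\beta\ge(m_0-1)W$, that is, $\beta\ge(7\cdot2^\ell-8)/6\ge2^\ell$.

If jobs may depart, alternate between $I^+$ and $I^-$.
Each change consists of updates of total size less than $6W$, and by~\eqref{eq:far} it forces a migration of $(m_0-1)W$.
As the number of changes grows, the credit from the initial arrivals becomes negligible, and we obtain the same bound.
\end{proof}

\noindent\textbf{Remark:}
The proof uses only that all loads equal $T$.
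This also follows if the minimum load is at least $T/(1+\eps)$, so Theorem~\ref{thm:lower} holds for maximizing the minimum load as well.

\section{Bundles of Jobs: Part~\ref{p:upper} of Theorem~\ref{thm:main}}\label{sec:upper}
We return to the notation of Section~\ref{sec:prelim}.
We first define the schedules that the algorithm maintains, then prove a proximity theorem for them, and finally give the algorithm.

\subsection{Tidy Schedules}
Let $B=2^b$ be the least power of two with $B\ge2k+1$, so $b=\Oh(\log\log(1/\eps))$.
Put $g=\eps\Lambda/B$ and $X=\lfloor e^{3E}\rfloor$.

A \emph{bundle} is a set of $2^t$ large jobs of one type, for some $t\in\N$, whose total rounded size is at most $\Lambda$.
We call this total the \emph{size} of the bundle; it is a grid number.
The \emph{class} of a bundle is its size rounded down to a multiple of $g$.
Grid numbers of value at least $\Lambda/B=Eg$ are already multiples of $g$.
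So every class lies in the set
\[
\mathcal A=\{g,2g,\dots,(E-1)g\}\cup\{\text{grid numbers in }[\Lambda/B,\Lambda]\}\enspace,
\]
which has $r=(b+1)E$ elements.
Give $a\in\mathcal A$ the weight $\omega_a=a/\Lambda$.
Using $E^{E-1}/(E-1)!\le e^E$, we can bound the group size of Lemma~\ref{lem:groups} by
\begin{equation}\label{eq:K}
K:=\prod_{a\in\mathcal A}\frac{23}{\omega_a}\le23^r\cdot(eB)^E\cdot B^{bE}\le(63B)^r=2^{\Oh(Eb^2)}\enspace.
\end{equation}
The \emph{profile} of a set of bundles is the vector in $\N^{\mathcal A}$ that counts its bundles of each class.

\begin{definition}[Tidy schedule]
A machine is \emph{regular} if its large jobs are partitioned into at most $B$ bundles whose classes sum to at most $T$; the partition is recorded with the schedule.
A schedule of large jobs is \emph{tidy} if all but at most $X$ machines are regular and the remaining ones have rounded load at most $T$.
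\end{definition}

A bundle exceeds its class by less than $g$.
Hence in a tidy schedule every machine has rounded load less than $T+Bg=T+\eps\Lambda$, and therefore at most $E$ large jobs.

A tidy schedule stays tidy when the threshold grows.
Indeed, bundles of jobs that become small disappear, and $g$ is multiplied by a power of two, so the class of a remaining bundle can only decrease.

\begin{lemma}\label{lem:tidy}
The current large jobs have a tidy schedule.
\end{lemma}
\begin{proof}
Start with any packing of their multiplicity vector.
Call a configuration $\ve c$ \emph{complex} if $\prod_j(c_j+1)>E^2+1$.
The total rounded size of an integer vector between $\ve0$ and $\ve c$ is a multiple of $\eps^2\Lambda$ in $[0,\Lambda]$, so it takes at most $E^2+1$ values.
If $\ve c$ is complex, two distinct such vectors $\ve x,\ve x'$ therefore have equal total size, and $\ve c\pm(\ve x-\ve x')$ are both configurations.
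Whenever two machines use the same complex $\ve c$, give them these two configurations instead.
This increases the sum of the squared Euclidean norms of the $m$ configurations, an integer that is at most $mE^2$.
So after at most $mE^2$ exchanges, no complex configuration is used twice.

For each $h\in\N$, at most $E$ types satisfy $2^h\le Ep_j/\Lambda<2^{h+1}$.
As $-\ln(1-y)\le2y$ for $0\le y\le1/2$, the number of all configurations is at most
\[
e^E\sum_{\ve c\in\N^d}e^{-\sum_jc_jEp_j/\Lambda}
=e^E\prod_j\frac1{1-e^{-Ep_j/\Lambda}}
\le\exp\Bigl(E+2E\sum_{h\ge0}e^{-2^h}\Bigr)\le e^{3E}\enspace.
\]
Thus at most $X$ machines use a complex configuration.
On every other machine, split the $c_j$ jobs of type $j$ into bundles according to the binary expansion of $c_j$.
This gives at most $\sum_j\log(c_j+1)\le\log(E^2+1)\le B$ bundles, so the machine is regular.
\end{proof}

\subsection{Proximity theorem}
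The regular machines form a solution of a block-structured program.
Each machine is a block that chooses a profile.
Each job type is a block that chooses how to split its jobs into bundles.
The blocks are linked only by the $r$ equations which say that, in each class, the machines offer as many slots as there are bundles.
Following~\cite{KKLMO}, we decompose the difference of two solutions within the blocks and apply Lemma~\ref{lem:groups} to the linking equations alone.

\begin{theorem}\label{thm:proximity}
Suppose the new job is large, and let $\sigma$ be a tidy schedule of the other large jobs.
Then all large jobs have a tidy schedule that differs from $\sigma$ on at most $E\bigl(X+(2XE+1)K\bigr)$ of the old jobs.
\end{theorem}
\begin{proof}
Let $\sigma'$ be a tidy schedule of all large jobs, given by Lemma~\ref{lem:tidy}.
After permuting the machines of $\sigma'$, there is a set $M_0$ of at most $X$ machines outside which all machines are regular in both schedules.
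Call the bundles outside $M_0$ \emph{old} if they belong to $\sigma$ and \emph{new} if they belong to $\sigma'$.
Let $n_j$ and $n'_j$ be the numbers of jobs of type $j$ in old and in new bundles.
The set $M_0$ holds at most $XE$ large jobs in each schedule, so
\begin{equation}\label{eq:imbalance}
\sum_j|n_j-n'_j|\le2XE+1\enspace.
\end{equation}

\paragraph{Decomposing the blocks.}
For each type $j$, add $|n_j-n'_j|$ \emph{dummy} bundles of one job each to the side, old or new, with fewer jobs of type $j$.
Both sides now have equally many jobs of this type, and we partition their bundles into \emph{pieces} as follows.
Take a largest remaining bundle of type $j$ from either side, say with $2^t$ jobs.
From the other side take remaining bundles of type $j$, in order of non-increasing cardinality, until they contain at least $2^t$ jobs.
There are enough of them, as the remaining totals are equal.
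They contain exactly $2^t$ jobs, because each cardinality taken divides both $2^t$ and the sum of the earlier ones.
These bundles, together with the first one, form a piece.
The two sides of a piece have equally many jobs, and each side has total size at most $\Lambda$.

\paragraph{Selecting the changes.}
For a machine $i\notin M_0$, let $\ve v_i$ be its profile in $\sigma'$ minus its profile in $\sigma$.
For a piece $P$, let $\ve v_P$ be the profile of its old bundles minus the profile of its new bundles, ignoring dummies.
Each of these vectors is a difference of two profiles of $\omega$-norm at most $1$.
Their sum is $\ve0$, since every old or new bundle is counted once with each sign.
By Lemma~\ref{lem:groups} and~\eqref{eq:K}, they split into zero-sum groups of at most $K$ members.
\emph{Select} all machines and pieces of those groups that contain a piece with a dummy.
By~\eqref{eq:imbalance}, at most $(2XE+1)K$ machines and pieces are selected.

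\paragraph{Building the schedule.}
Give each machine outside $M_0$ \emph{slots}, labeled by classes, according to its profile in $\sigma'$ if it is selected and according to its profile in $\sigma$ otherwise.
Make a list of bundles, each specified by type and cardinality: take the new bundles of the selected pieces and the old bundles of the unselected pieces, omitting dummies.
If $\ve q$ is the profile of all old bundles, then the slots and the list have profiles
\[
\ve q+\sum_{i\text{ selected}}\ve v_i\qquad\text{and}\qquad\ve q-\sum_{P\text{ selected}}\ve v_P\enspace.
\]
These are equal, because the selected vectors sum to $\ve0$.
Moreover, an unselected piece has no dummy, so its old and new bundles contain equally many jobs.
Hence the list asks for exactly $n'_j$ jobs of type $j$.

Leave in place every old bundle whose piece and machine are both unselected; it fills a slot of its machine.
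Take all other large jobs off their machines.
From them and the new job, form the remaining bundles of the list, and put each into a free slot of its class.
All machines outside $M_0$ are now regular.
The jobs left over have the same types as those that $\sigma'$ puts on $M_0$, and we place them as $\sigma'$ does.
The result is tidy.
Every job that was taken off was on a machine of $M_0$, on a selected machine, or in a selected piece, and each of these accounts for at most $E$ jobs.
\end{proof}

\subsection{Algorithm}
\begin{proof}[Proof of Theorem~\ref{thm:main}, part~\ref{p:upper}]
\emph{Description of the algorithm.}
We maintain a tidy schedule of the large jobs.
When a job arrives, we update the threshold.
If the job is large, we apply Theorem~\ref{thm:proximity}; otherwise we move no large job.
Small jobs are handled by Lemma~\ref{lem:small}.

\emph{Correctness.}
Raising the threshold preserves tidiness, and tidy schedules have rounded loads at most $T+\eps\Lambda$.
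So the algorithm is $(1+6\eps)$-competitive.

\emph{Complexity.}
A small arrival causes no migration.
A large job has size between $\eps\Lambda$ and $\Lambda$.
By Lemma~\ref{lem:small}, Theorem~\ref{thm:proximity}, and~\eqref{eq:K}, the migration factor is therefore at most
\[
3E\Bigl(1+E\bigl(X+(2XE+1)K\bigr)\Bigr)=2^{\Oh((1/\eps)(\log\log(1/\eps))^2)}\enspace.
\]
For fixed $\eps$, all steps in the proofs of Lemma~\ref{lem:tidy} and Theorem~\ref{thm:proximity} take polynomial time.
\end{proof}

\section{Amortized Migration: Part~\ref{p:amort} of Theorem~\ref{thm:main}}\label{sec:amort}
Let $\ve v\in\FF$ be the multiplicity vector of the current large jobs.
The algorithm of this section keeps a packing of some vector $\ve w\ge\ve v$.
It regards this packing as a set of slots, in which the large jobs are placed according to their types.
Spare slots absorb arrivals at no cost, and the task is to choose them well.

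\subsection{One-Sided Proximity and Guessing}
Put $M=(23E)^d$.

\begin{lemma}\label{lem:onesided}
Let a packing of $\ve u$ be given, let $\ve y\in\FF$, and put $\Delta=\|(\ve y-\ve u)^+\|_1$.
Changing the configurations of at most $M\Delta$ machines yields a packing of a vector $\ve w$ with $\ve w\ge\ve y$ and $\ve w\ge\ve u-EM\Delta\ve1$.
\end{lemma}
\begin{proof}
Let $\ve c^1,\dots,\ve c^m$ be the given packing, and let $\bar{\ve c}^1,\dots,\bar{\ve c}^m$ be a packing of $\ve y$.
Consider the vectors $\bar{\ve c}^i-\ve c^i$ together with, for each $j$, $(u_j-y_j)^+$ copies of $\ve e_j$ and $(y_j-u_j)^+$ copies of $-\ve e_j$.
They sum to $\ve0$ and have norm at most $2$ for the weights $\omega_j=p_j/\Lambda\ge\eps$.
By Lemma~\ref{lem:groups} they split into zero-sum groups of at most $M$ members.
Select the at most $\Delta$ groups that contain one of the added vectors $-\ve e_j$, and switch their machines from $\ve c^i$ to $\bar{\ve c}^i$.
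The selected groups contain all added negative unit vectors and some of the added positive ones.
Hence the new sum satisfies
\[
\ve w\ge\ve u+(\ve y-\ve u)^+-(\ve u-\ve y)^+=\ve y\enspace.
\]
The second inequality holds because each switched machine loses at most $E$ slots.
\end{proof}

\begin{lemma}\label{lem:guess}
For every finite nonempty $Y\subseteq\N^d$ there is a vector $\ve u\in\N^d$ such that
\begin{enumerate}
\item[(a)] $\ve u\le\ve y$ for some $\ve y\in Y$, and
\item[(b)] for every $j$, at least $|Y|/d$ points $\ve y\in Y$ satisfy $y_j\le u_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $u_j$ be the largest integer such that fewer than $|Y|/d$ points have $y_j<u_j$.
Maximality gives~(b).
Fewer than $|Y|$ points have $y_j<u_j$ for some $j$, which gives~(a).
\end{proof}

\subsection{Algorithm}
\begin{proof}[Proof of Theorem~\ref{thm:main}, part~\ref{p:amort}]
\emph{Description of the algorithm.}
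A \emph{phase} is a maximal period with a constant threshold.
While there is no large job, only Lemma~\ref{lem:small} is used.
Otherwise let $N$ be the least power of two with $\sum_jp_jv_j\le N\eps\Lambda$; in particular $\|\ve v\|_1\le N$.
An \emph{epoch} is a maximal part of a phase in which $N$ is constant.
Within an epoch, put
\[
Q=2E^3M^2d^2,\qquad G=\lceil N/Q\rceil,\qquad D=EMd\,(G-1)\enspace,
\]
and consider the set of possible futures at scale $G$,
\[
Y=\bigl\{\ve y\in\{0,\dots,Q\}^d\ \big|\ G\ve y\in\FF,\ \ve y\ge\lfloor\ve v/G\rfloor\bigr\}\enspace.
\]
This set shrinks as jobs arrive, but it always contains $\lfloor\ve v/G\rfloor$.

The algorithm holds a guess $\ve u$ and keeps a packing of a vector $\ve w\ge\ve t$, where the \emph{target} is
\[
\ve t=\max\{\ve v,\ G\ve u-D\ve1\}\enspace.
\]
It \emph{rebuilds} at the start of each epoch and whenever $\lfloor\ve v/G\rfloor\not\le\ve u$.
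To rebuild, it chooses $\ve u$ by Lemma~\ref{lem:guess} for the current $Y$, computes a packing of $\ve t$, and places all large jobs anew.

Any other arrival of a large job raises at most one entry of $\ve t$, by one.
If $\ve w\ge\ve t$ still holds, the job goes into a free slot.
Otherwise the algorithm applies Lemma~\ref{lem:onesided} to $\ve w$ and $\ve t$, with $\Delta=1$.
It then puts the new job and the at most $EM$ large jobs of the changed machines into free slots.
Small jobs are handled by Lemma~\ref{lem:small}.

\emph{Correctness.}
We have to show that $\ve t\in\FF$ at all times.
By Lemma~\ref{lem:guess}(a) and down-closure, $G\ve u\in\FF$.
Right after a rebuild we have $\lfloor\ve v/G\rfloor\le\ve u$ by Lemma~\ref{lem:guess}(b), and this remains true until the next rebuild.
Hence
\begin{equation}\label{eq:box}
\ve v\le G\ve u+(G-1)\ve1\enspace,
\end{equation}
so $\|(\ve v-G\ve u)^+\|_1\le d(G-1)$.
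Lemma~\ref{lem:onesided}, applied to $G\ve u$ and $\ve v$, gives a vector of $\FF$ that dominates both $\ve v$ and $G\ve u-D\ve1$.
Thus $\ve t\in\FF$.
All rounded loads are at most $T$, so the algorithm is $(1+6\eps)$-competitive.

\emph{Complexity.}
Consider a rebuild that is not the first of its epoch.
Then $\lfloor v_j/G\rfloor>u_j$ for some $j$, so by Lemma~\ref{lem:guess}(b) the set $Y$ has lost at least a $1/d$ fraction of its points since the previous rebuild.
As $1\le|Y|\le(Q+1)^d$, an epoch has at most
\[
\rho=1+d^2\ln(Q+1)=\Oh(d^3k)
\]
rebuilds.
Each of them places large jobs of total size at most $2N\eps\Lambda$.

While a guess is in use, the target only grows.
By~\eqref{eq:box} it stays between $G\ve u-D\ve1$ and $G\ve u+(G-1)\ve1$.
Since $G-1<N/Q$, the number of times it grows is at most
\[
d(D+G-1)\le2EMd^2(G-1)\le\frac{N}{E^2M}\enspace.
\]
Each time, at most $EM$ old jobs of size at most $\Lambda$ move.
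This adds at most $N\eps\Lambda$ per guess.
So, apart from first placements, the large jobs moved in an epoch have total size at most $3\rho N\eps\Lambda$.

Now fix any point in time.
Within a phase, $N$ at least doubles from one epoch to the next.
For the last epoch of the phase so far, $N\eps\Lambda$ is less than twice the total size of the large jobs of the phase.
Thus the phase moves at most $12\rho$ times that total size.
A job of size $p$ is present and large only while $p\le T\le Ep$, hence in at most $kE+1=d$ phases.
Summing over the phases, adding first placements, and applying Lemma~\ref{lem:small}, we obtain the amortized migration factor
\[
3(12\rho d+1)=\Oh(d^4k)=\Oh\bigl(\eps^{-4}\log^5(1/\eps)\bigr)\enspace.
\]
For fixed $\eps$ the set $Y$ is found by a constant number of membership tests in $\FF$, so every step takes polynomial time.
\end{proof}

\section{Research Directions}\label{sec:directions}
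The first question is whether migration factor $2^{\Oh(1/\eps)}$ can be achieved.
Our loss comes from the bundles of size at least $\Lambda/B$, whose classes are as fine as the job types.
Second, we have not optimized the polynomial in part~\ref{p:amort} of Theorem~\ref{thm:main}, and its true degree is unknown.
Finally, the lower bound concerns ratios very close to $1$.
It would be interesting to find the exact trade-off between ratio and migration at moderate ratios below $4/3$.

\end{document}
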